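# Von Neumann regular rings need not be separative

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every conical commutative monoid order-embeds in the monoid of finitely generated projective modules over a von Neumann regular algebra, over any prescribed field. This answers the Separativity Problem negatively, for regular rings and hence for exchange rings. We also obtain a directly finite regular ring whose 2×2 matrix ring is not directly finite, and a simple, stably finite regular ring that is not unit-regular and has perforated $K_0$.

## 1. Introduction

Rings are unital, monoids are commutative, and "regular" means von Neumann regular. Let $V(R)$ be the monoid of isomorphism classes of finitely generated projective right $R$-modules. In a monoid, $a\le b$ means that $a+c=b$ for some $c$. A monoid is *conical* if $a+b=0$ forces $a=b=0$. An *order-embedding* is an injective homomorphism that reflects $\le$.

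Goodearl and Wehrung [GW] determined $V(R)$ for right self-injective regular rings, and the dimension monoids of complete, meet-continuous, complemented modular lattices. These are explicit monoids of continuous functions. In particular, they are *separative*:
$$2a=a+b=2b\ \Longrightarrow\ a=b .$$
Which laws of dimension theory survive without completeness? The main test case is the **Separativity Problem** of Ara, Goodearl, O'Meara and Pardo [AGOP]: is $V(R)$ separative for every regular ring, or for every exchange ring? It is listed as open in [AGN+] and, in September 2026, in [ABC+].

**Previous results.** Bergman and Dicks [B, BD] realized every conical monoid with order-unit as $V(R)$ for a hereditary algebra $R$. For regular $R$, the monoid $V(R)$ must have refinement. Wehrung showed that every conical monoid order-embeds in a conical refinement monoid [W1], and that some conical refinement monoids of size $\aleph_2$ are not realized by regular rings [W2].

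Regular rings realize all finitely generated conical refinement monoids [ABP], and more generally all countable super adaptable monoids [ABC+]. All of these are separative and unperforated. Bergman found a directly finite regular ring that is not unit-regular [G, Example 5.10], but it is not simple.

We prove that no cancellation or comparison law survives.

**Theorem A.** *Let $k$ be a field and $M$ a conical monoid with order-unit $u$. There are a regular $k$-algebra $R$ and an order-embedding $M\to V(R)$ sending $u$ to $[R]$.*

Any conical monoid order-embeds in one with an order-unit, by adjoining an element $\infty$.

**Corollary B.** *Over every field there is a nonzero, directly finite regular algebra $S$ with $S^2\cong S^3$ as modules. Thus $V(S)$ is not separative and $M_2(S)$ is not directly finite.*

**Theorem C.** *Over every countable field there is a countable, simple, stably finite regular algebra $R$ such that:*

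1. *$V(R)$ is not separative, so $R$ is not unit-regular;*
2. *some $x\in K_0(R)$ satisfies $2x>0$ but $x\not\ge0$.*

Corollary B and Theorem C also answer Problems 1 and 3 of Goodearl's book [G] negatively. We do not settle the exact realization problem for countable refinement monoids, or separativity for C\*-algebras of real rank zero.

Theorem A has a lattice form. The finitely generated submodules of $R^{(\mathbb N)}$ form a sectionally complemented modular lattice, in which two isomorphic submodules are perspective to a common third one. Its dimension monoid is therefore $V(R)$, by [GW, §5-2]. So every conical monoid order-embeds in the dimension monoid of such a lattice.

**Method.** We adjoin complements freely, using finitely presented functors on representations of a quiver. Invariants with values in a group cannot detect a failure of cancellation, so we construct an index with values in $M$ itself. It is obtained by iterating a degeneration of representations over a valued field with a Frobenius-like automorphism. A semicontinuity argument shows that the index does not depend on the choices made.

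## 2. The ring

### 2.1. A quiver

Choose a presentation
$$M=\mathbb N^{(\mathcal I)}/\langle p_j=q_j : j\in\mathcal J_0\rangle$$
in which $p_j,q_j$ are nonzero and have disjoint supports. For example, take generators $x_a,y_a$ for $a\in M\setminus\{0\}$ and relations $x_a=y_a$, $x_a+x_b=y_{a+b}$. Write $\langle c\rangle\in M$ for the class of $c\in\mathbb N^{(\mathcal I)}$.

Our quiver has sources $\mathcal I$ and sinks $\mathcal J=\mathcal J_0\sqcup\mathcal J_1\sqcup\cdots$. Elements of $\mathcal J_n$ have *level* $n$, and $\mathcal J_+=\mathcal J\setminus\mathcal J_0$. Each sink $j$ comes with a vector $d_j\in\mathbb N^{(\mathcal I)}$, and there are $d_j(i)$ arrows $i\to j$.

Representations are over $k$ and have finite total dimension. We write $N(v)$ for the space of $N$ at a vertex $v$, and $\dim_{\mathcal I}N$ for the source part of its dimension vector. Let $S_v$ be the simple representation at $v$, and put $S(c)=\bigoplus_iS_i^{c(i)}$.

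For $j\in\mathcal J_0$ put $d_j=p_j+q_j$. Recursively, let $\mathcal J_{n+1}$ contain one sink $j$ for each isomorphism class of morphisms
$$\nu_j:N_j\to S(d_j),$$
where $d_j\in\mathbb N^{(\mathcal I)}$ and $N_j$ is a representation of the quiver on $\mathcal I\cup\mathcal J_0\cup\dots\cup\mathcal J_n$. Let $\mathcal C$ be the category of representations of the resulting quiver. Its objects have finite support, so every morphism $N\to S(d)$ in $\mathcal C$ is isomorphic to some $\nu_j$.

Let $I_j$ be the representation with $k$ at $j$, with $k^{d_j(i)}$ at each source $i$, and with the arrows $i\to j$ acting as the coordinate functionals. There is an exact sequence
$$0\to S_j\to I_j\to S(d_j)\to0.$$
For $j\in\mathcal J_0$, let $P_j,Q_j\subseteq I_j$ be the preimages of $S(p_j)$ and $S(q_j)$.

A source vector of a power of $I_j$ is determined by its images under the arrows. Hence, over any extension field, a subrepresentation $Y$ of a power of $I_j$, $P_j$ or $Q_j$ satisfies, respectively,
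$$\dim_{\mathcal I}Y\le \dim Y(j)\cdot d_j,\qquad \dim_{\mathcal I}Y\le \dim Y(j)\cdot p_j,\qquad \dim_{\mathcal I}Y\le \dim Y(j)\cdot q_j. \tag{1}$$

### 2.2. A quotient category

Let $\mathcal F$ be the category of finitely presented contravariant $k$-linear functors from $\mathcal C$ to vector spaces, and write $\widehat N=\operatorname{Hom}(-,N)$. We use the following standard facts [Au]. The category $\mathcal F$ is abelian, and each $F\in\mathcal F$ has a projective resolution
$$0\to\widehat{N'}\to\widehat N\to\widehat{N''}\to F\to0$$
given by a morphism $\varphi:N\to N''$ with kernel $N'$. The class $[F]=[N'']-[N]+[N']$ in the *split* Grothendieck group of $\mathcal C$ is well defined and additive on short exact sequences. By Krull–Schmidt, objects of $\mathcal C$ with equal classes are isomorphic.

Put $E(c)=\widehat{S(c)}$. For $\nu:N\to S(d_j)$, consider the composite
$$\theta:\widehat{I_j}\to E(d_j)\to\operatorname{coker}\widehat\nu ,$$
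and set $Z(j,\nu)=\ker\theta\oplus\operatorname{coker}\theta$. Let $N^0=\ker\nu$ and $N^+=N\times_{S(d_j)}I_j$. The functor $\operatorname{coker}\theta$ is presented by $N\oplus I_j\to S(d_j)$, whose kernel is isomorphic to $N^+$. Therefore
$$[\operatorname{coker}\theta]=[S(d_j)]-[N]-[I_j]+[N^+],\qquad[\ker\theta]=[N^+]-[N^0].$$

For $j\in\mathcal J_+$ let $Z_j=Z(j,\nu_j)$. For $j\in\mathcal J_0$ let $Z_j$ be the direct sum of the $Z(j,\nu)$ for the two inclusions of $S(p_j)$ and $S(q_j)$ in $S(d_j)$. Then
$$\begin{aligned}[Z_j]&=2[P_j]+2[Q_j]-2[I_j]+[S(d_j)]&&(j\in\mathcal J_0),\\ [Z_j]&=2[N_j^+]-[N_j]-[N_j^0]-[I_j]+[S(d_j)]&&(j\in\mathcal J_+).\end{aligned}\tag{2}$$

Let $\mathcal N$ be the Serre subcategory generated by the $Z_j$. Its objects are those having a finite filtration whose factors are subquotients of the $Z_j$. Let $\mathcal A=\mathcal F/\mathcal N$ be the quotient abelian category [Ga].

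In $\mathcal A$, the maps $\theta$ used to define the $Z_j$ are invertible. Thus $E(p_j)\cong E(q_j)$, so the isomorphism class of $E(c)$ depends only on $\langle c\rangle$. Moreover, every subobject of $E(d)$ in $\mathcal A$ comes from one in $\mathcal F$, and so is the image of some $\widehat{\nu_j}$. The inverse of $\theta$ splits the corresponding quotient map. Hence every subobject of $E(d)$ is a direct summand.

Choose $c_0$ with $\langle c_0\rangle=u$ and put
$$R=\operatorname{End}_{\mathcal A}E(c_0).$$
Kernels and images of endomorphisms of $E(c_0)$ are summands, so $R$ is regular. The monoid $V(R)$ consists of the isomorphism classes of summands of finite powers of $E(c_0)$. We obtain a homomorphism $M\to V(R)$, $\langle c\rangle\mapsto E(c)$, sending $u$ to $[R]$.

### 2.3. The index

Call a finite unordered list $\mathbf F$ of objects of $\mathcal F$ *balanced* if
$$\sum_{F\in\mathbf F}[F]=\sum_it(i)[S_i]+\sum_jm_j[Z_j]\qquad\text{with }t\in\mathbb Z^{(\mathcal I)},\ m\in\mathbb N^{(\mathcal J)}.\tag{3}$$
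The pair $(t,m)$ is unique, because $[Z_j]$ has nonzero dimension at $j$ and dimension zero at every other sink of equal or higher level. We write $+$ for concatenation of lists.

**Proposition 1.** *There is a function $\rho$ from balanced lists to $M$ such that:*

1. *$\rho(\mathbf F+\mathbf G)=\rho(\mathbf F)+\rho(\mathbf G)$;*
2. *$\rho(\mathbf F)=\langle c\rangle$ if $\mathbf F$ has total class $[S(c)]$;*
3. *$\rho(\mathbf F)=0$ if $\mathbf F$ has total class $[Z_j]$.*

This is proved in Sections 3 and 4.

**Proof of Theorem A.** Suppose that there is a monomorphism $E(a)\to E(b)$ in $\mathcal A$. It is represented by a morphism $f:A\to E(b)/B$ of $\mathcal F$, where $A\subseteq E(a)$ and the objects $E(a)/A$, $B$, $\ker f$ lie in $\mathcal N$.

Let $\mathbf d$ be the one-term list $(\operatorname{im}f)$. Then $E(a)$ has a filtration with factors $\mathbf d+\mathbf n$, and $E(b)$ has one with factors $\mathbf d+\mathbf f$. Here each member of $\mathbf n$ has the form $Z'/Z''$ with $Z''\subseteq Z'\subseteq Z_j$ for some $j$. Let $\mathbf n^c$ list the corresponding objects $Z''$ and $Z_j/Z'$. By Proposition 1, $\rho(\mathbf n+\mathbf n^c)=0$.

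The list $\mathbf f+\mathbf n^c$ is balanced, since its class differs from that of $\mathbf n+\mathbf n^c$ by $[S(b)]-[S(a)]$. Grouping $\mathbf d+\mathbf f+\mathbf n+\mathbf n^c$ in two ways gives
$$\langle b\rangle=\rho(\mathbf d+\mathbf f)+\rho(\mathbf n+\mathbf n^c)=\rho(\mathbf d+\mathbf n)+\rho(\mathbf f+\mathbf n^c)=\langle a\rangle+\rho(\mathbf f+\mathbf n^c).$$
Thus $\langle a\rangle\le\langle b\rangle$.

If the monomorphism is an isomorphism, then $\operatorname{coker}f\in\mathcal N$. We may then take the members of $\mathbf f$ to be subquotients of the $Z_j$ as well, and define $\mathbf f^c$ in the same way. Now
$$\rho(\mathbf f+\mathbf n^c)+\rho(\mathbf n+\mathbf f^c)=\rho(\mathbf n+\mathbf n^c)+\rho(\mathbf f+\mathbf f^c)=0.$$
Since $M$ is conical, $\rho(\mathbf f+\mathbf n^c)=0$, and so $\langle a\rangle=\langle b\rangle$. ∎

## 3. Iterating an approximate homomorphism

Let $K\supseteq k$ be a field with a non-archimedean absolute value that is trivial on $k$, and let $\Omega$ be its residue field. Suppose we are given $\varepsilon\in K$ with $0<|\varepsilon|<1$, and a $k$-automorphism $\sigma$ of $K$ with
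$$|\sigma a|=|a|^4 .$$
It induces an automorphism $\bar\sigma$ of $\Omega$.

For a finite-dimensional $k$-space $L$, give $L_K=L\otimes_kK$ the maximum norm in any $k$-basis, and let $\sigma$ act on coordinates. Linear maps defined over $k$ are contractions, and injective ones are isometries.

For a subspace $X\subseteq L_K$, let $\overline X\subseteq L_\Omega$ be the image of its unit ball. Row reduction at a Plücker coordinate of maximal absolute value shows that $\dim\overline X=\dim X$. It also shows that the nonzero Plücker coordinates of $\overline X$ correspond to those of $X$ of maximal absolute value.

A *machine* consists of objects $W,\mathrm{In},\mathrm{Out}$ of $\mathcal C$ and a vertex-preserving $K$-linear map
$$\gamma:(W\oplus\mathrm{In})_K\to(W\oplus\mathrm{Out})_K$$
such that, for all $x$ and all arrows $\alpha$,
$$|\varepsilon|^3\|x\|\le\|\gamma x\|\le\|x\|,\qquad\|\alpha\gamma x-\gamma\alpha x\|\le|\varepsilon|\,\|\gamma x\|.\tag{4}$$

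Define vertex-graded subspaces $X_n\subseteq(W\oplus\mathrm{Out}^n)_K$ by $X_0=0$ and
$$X_{n+1}=\{(\gamma(\sigma w,v),\sigma o_1,\dots,\sigma o_n):(w,o_1,\dots,o_n)\in X_n,\ v\in\mathrm{In}_K\}.$$
The newest output occupies the first slot. Since $\gamma$ is injective, $X_n$ has dimension vector $n\dim\mathrm{In}$. Embed $\mathrm{Out}^n$ in $\mathrm{Out}^{n+1}$ by appending a zero. Then $X_n\subseteq X_{n+1}$, by induction.

**Lemma 2.** *$\overline{X_n}$ is a subrepresentation of $(W\oplus\mathrm{Out}^n)_\Omega$.*

*Proof.* Call a graded subspace $X$ *$\eta$-invariant* if for each $x\in X$ and each arrow $\alpha$ there is $x'\in X$ with $\|\alpha x-x'\|\le\eta\|x\|$. It suffices to show that $X_n$ is $|\varepsilon|$-invariant.

Assume this for $n$. Then $X=\sigma X_n\oplus\mathrm{In}_K$ is $|\varepsilon|^4$-invariant. We have $X_{n+1}=\tilde\gamma X$, where $\tilde\gamma=\gamma\oplus\mathrm{id}$ also satisfies (4). For $x,x'\in X$ as above,
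$$\|\alpha\tilde\gamma x-\tilde\gamma x'\|\le\max\bigl(|\varepsilon|\|\tilde\gamma x\|,\ |\varepsilon|^4\|x\|\bigr)\le|\varepsilon|\|\tilde\gamma x\|.\qquad∎$$

Put $Y_n=\overline{X_n}\cap\mathrm{Out}_\Omega^n$. This is a subrepresentation of dimension vector $n\dim\mathrm{In}+O(1)$. Let $z$ be the semilinear shift $z(o_1,\dots,o_n)=(0,\bar\sigma o_1,\dots,\bar\sigma o_n)$. Then
$$Y_n+zY_n\subseteq Y_{n+1}.\tag{5}$$
Indeed, any $y\in Y_n$ lifts to $(w,o)\in X_n$ with $\|w\|<1$. Since $\gamma$ is a contraction, $(\gamma(\sigma w,0),\sigma o)$ reduces to $zy$.

**Lemma 3.** *Let $L$ be a $k$-subspace of $\mathrm{Out}(j)$. There are integers $\lambda=\lambda(L)\ge0$ and $n_0$ such that, for all $n$,*
$$\lambda\,(n-n_0)\le\dim(Y_n\cap L_\Omega^n)\le\lambda n .$$

*Proof.* Let $Y=\bigcup_n Y_n$, and let $\Lambda_i\subseteq L_\Omega$ be the space of $i$-th entries of elements of $Y\cap L_\Omega^i$. By (5), $\bar\sigma\Lambda_i\subseteq\Lambda_{i+1}$. So $\dim\Lambda_i$ increases to a final value $\lambda$, attained at some $i_0$. Then $\dim(Y_n\cap L^n_\Omega)\le\sum_{i\le n}\dim\Lambda_i\le\lambda n$.

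Choose $y_1,\dots,y_\lambda\in Y\cap L_\Omega^{i_0}$ with independent $i_0$-th entries. They lie in some $Y_{n_0}$. The vectors $z^sy_l$ with $0\le s\le n-n_0$ are independent elements of $Y_n\cap L_\Omega^n$. ∎

We call $\lambda(L)$ the *rate* of $L$. Both (5) and Lemma 3 use only the vertex $j$ and the fact that $\gamma$ is an injective contraction there.

## 4. Proof of Proposition 1

### 4.1. The fields

Let $k'$ be obtained from $k$ by adjoining, for each $j\in\mathcal J_+$, infinitely many indeterminates *reserved for $j$*. Put
$$D=k'[\varepsilon_n,\tau_n:n\in\mathbb Z],$$
and let $\sigma$ be the $k'$-automorphism that raises each index by one. Write $\varepsilon=\varepsilon_0$ and $\tau=\tau_0$.

For $r\in[0,1]$ assign the weights
$$|\varepsilon_n|_r=2^{-4^n},\qquad|\tau_n|_r=r^{4^n},$$
and let $|f|_r$ be the largest weight of a monomial occurring in $f\in D$. This is a multiplicative seminorm with $|\sigma f|_r=|f|_r^4$. For fixed $f$ it is continuous in $r$.

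Let $K_r$ be the fraction field of $D/\{f:|f|_r=0\}$. It satisfies the hypotheses of Section 3. In $K_0$ all the $\tau_n$ vanish.

### 4.2. The machines

For a morphism $\varphi:N\to N''$ in $\mathcal C$ with kernel $N'$, choose a vertex-preserving $k$-linear retraction $\pi:N\to N'$, and define
$$\delta_\varphi:N_K\to(N'\oplus N'')_K,\qquad x\mapsto(\varepsilon\pi x,\varphi x).$$
This is the usual degeneration of an extension to a split one. Since $(\pi,\varphi)$ is injective, $|\varepsilon|\|x\|\le\|\delta_\varphi x\|\le\|x\|$. The map $\alpha\pi-\pi\alpha$ vanishes on $N'$, so it factors through $\varphi$. Hence
$$\|\alpha\delta_\varphi x-\delta_\varphi\alpha x\|\le|\varepsilon|\|\varphi x\|\le|\varepsilon|\|\delta_\varphi x\|.$$
So both $\delta_\varphi$ and $\varepsilon^2\delta_\varphi$ satisfy (4).

For $j\in\mathcal J_+$, the projections $N_j^+\to N_j$ and $N_j^+\to I_j$ have kernels $S_j$ and $N_j^0$. Fix retractions for them, and call the resulting maps $\delta_j'$ and $\delta_j''$. Also fix a presenting morphism and a retraction for each object of $\mathcal F$.

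Let $\mathbf F$ satisfy (3), and choose $t^\pm\in\mathbb N^{(\mathcal I)}$ with $t=t^+-t^-$. Let $\varphi:N\to N''$ be the direct sum of the presentations of the members of $\mathbf F$, with the direct sum of their retractions. Put
$$\begin{aligned}
W&=N\oplus\bigoplus_{j\in\mathcal J_+}(N_j^+)^{2m_j},\\
W'&=N'\oplus N''\oplus\bigoplus_{j\in\mathcal J_+}(N_j\oplus N_j^0)^{m_j},\\
\mathrm{In}&=S(t^-)\oplus\bigoplus_{j\in\mathcal J_0}I_j^{2m_j}\oplus\bigoplus_{j\in\mathcal J_+}I_j^{m_j},\\
\mathrm{Out}'&=S\Bigl(t^++\sum_jm_jd_j\Bigr)\oplus\bigoplus_{j\in\mathcal J_0}\bigl(P_j^{2m_j}\oplus Q_j^{2m_j}\bigr),\\
\mathrm{Out}''&=\bigoplus_{j\in\mathcal J_+}\bigl(S_j^{m_j}\oplus I_j^{m_j}\bigr),
\end{aligned}$$
and $\mathrm{Out}=\mathrm{Out}'\oplus\mathrm{Out}''$. By (2), (3) and Krull–Schmidt, there is an isomorphism in $\mathcal C$
$$g:W'\oplus\mathrm{In}\to W\oplus\mathrm{Out}'.$$

A *wiring* $\omega=(g,(h_j))$ consists of such an isomorphism and matrices $h_j\in GL_{2m_j}(k')$ for $j\in\mathcal J_+$. Given wirings $\omega,\omega'$ and $r\in[0,1]$, define $\gamma(\omega,\omega',r)$ over $K_r$ as the composite of three steps.

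1. Apply the matrix $(1-\tau)h_j+\tau h_j'$ to $(N_j^+)^{2m_j}$, for each $j\in\mathcal J_+$.
2. Apply $\delta_\varphi$ to $N$, apply $\delta_j'$ to the first $m_j$ copies of $N_j^+$, and apply $\varepsilon^2\delta_j''$ to the last $m_j$ copies. Leave $\mathrm{In}$ unchanged. The result lies in $W'\oplus\mathrm{In}\oplus\mathrm{Out}''$.
3. Apply $(1-\tau)g+\tau g'$ to $W'\oplus\mathrm{In}$, and leave $\mathrm{Out}''$ unchanged.

The matrices in steps 1 and 3 have entries of absolute value at most one. Their determinants are polynomials in $\tau$ with nonzero constant term, so have absolute value one. These steps are therefore isometries, and they commute with the arrows. Thus $\gamma(\omega,\omega',r)$ is a machine. For $r=0$ it depends only on $\omega$, and we denote it by $\gamma(\omega)$.

### 4.3. The value of a good machine

Call one of these machines *good at $j\in\mathcal J_+$* if $\lambda(S_j^{m_j}(j))=m_j$, and *good* if it is good at every such $j$.

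For $j\in\mathcal J_0$, let $a_j$ and $b_j$ be the rates of $P_j^{2m_j}(j)$ and $Q_j^{2m_j}(j)$. Since $\dim\mathrm{In}(j)=2m_j$, we have $a_j+b_j\le2m_j$. So the finite box
$$\mathcal B=\{x\in\mathbb Z^{(\mathcal J_0)}:a_j\le x_j\le2m_j-b_j\text{ for all }j\}$$
is nonempty. Set
$$c(x)=t+\sum_{j\in\mathcal J_0}(x_j-m_j)(p_j-q_j).\tag{6}$$

**Lemma 4.** *For a good machine, $c(x)\in\mathbb N^{(\mathcal I)}$ for every $x\in\mathcal B$, and $\langle c(x)\rangle$ is independent of $x\in\mathcal B$.*

*Proof.* The function $c$ is affine, so it suffices to prove positivity at a corner $x$ of $\mathcal B$.

Filter $\mathrm{Out}$ by adding its displayed summands one at a time. For $j\in\mathcal J_+$, put $S_j^{m_j}$ before $I_j^{m_j}$. For $j\in\mathcal J_0$, put $P_j^{2m_j}$ before $Q_j^{2m_j}$ if $x_j=a_j$, and after it otherwise. The factors of the induced filtration of $Y_n$ are subrepresentations of the $n$-th powers of these summands.

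A sink $j$ occurs only in its own two summands. At $j$, the earlier of the two factors is the intersection of $Y_n$ with the $n$-th power of that summand. By Lemma 3, the dimensions at $j$ are as follows.

- For $j\in\mathcal J_0$, the $P_j$-factor has dimension $nx_j+O(1)$, and the $Q_j$-factor has dimension $n(2m_j-x_j)+O(1)$.
- For $j\in\mathcal J_+$, the $I_j$-factor has dimension $O(1)$, by goodness.

Add the source dimensions of all the factors, apply (1), divide by $n$, and let $n\to\infty$. This gives
$$\dim_{\mathcal I}\mathrm{In}\le t^++\sum_jm_jd_j+\sum_{j\in\mathcal J_0}\bigl(x_jp_j+(2m_j-x_j)q_j\bigr).$$
The left side is $t^-+\sum_jm_jd_j+\sum_{j\in\mathcal J_0}m_j(p_j+q_j)$. So the inequality says exactly that $c(x)\ge0$.

Now let $x,x'\in\mathcal B$ be adjacent, with $c(x')=c(x)+p_j-q_j$. Both vectors are nonnegative, and $p_j,q_j$ have disjoint supports. Hence $c(x)=e+q_j$ and $c(x')=e+p_j$ for some $e\ge0$, and so $\langle c(x)\rangle=\langle c(x')\rangle$. Any two points of $\mathcal B$ are joined by such steps. ∎

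Call this element of $M$ the *value* of the good machine.

**Lemma 5.** *If $\gamma(\omega,\omega',r)$ and $\gamma(\omega',\omega,r)$ are good for all $r\in[0,1]$, then $\gamma(\omega)$ and $\gamma(\omega')$ have the same value.*

*Proof.* Consider $\gamma(\omega,\omega',r)$, in bases adapted to the vertices and the displayed summands. The recursion gives a basis of $X_n$ with entries in $D$ that do not depend on $r$. So the Plücker coordinates $\Delta_B$ of $X_n$ are fixed elements of $D$, and for each $r$ some $|\Delta_B|_r$ is nonzero.

Let $\mathfrak B(r)$ be the set of index sets $B$ for which $|\Delta_B|_r$ is maximal. By continuity, $\mathfrak B(r)\subseteq\mathfrak B(r_0)$ for all $r$ near a given $r_0$. For the coordinate subspace $\Omega^C$ on an index set $C$,
$$\dim(\overline{X_n}\cap\Omega^C)=\min_{B\in\mathfrak B(r)}|B\cap C|,$$
because the projection to the other coordinates has rank $\max_B|B\setminus C|$. So near $r_0$ this dimension is at least its value at $r_0$.

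Let $L$ be $P_j^{2m_j}(j)$ or $Q_j^{2m_j}(j)$, with rate $\lambda$ at $r_0$. Choose $n$ such that $\dim(Y_n\cap L^n_\Omega)>(\lambda-1)n$ at $r_0$. This inequality persists near $r_0$. Rates are integers and satisfy the upper bound in Lemma 3, so the rate of $L$ is at least $\lambda$ near $r_0$.

It follows that $\mathcal B(r)\subseteq\mathcal B(r_0)$ near $r_0$. By Lemma 4, the value is locally constant on $[0,1]$, hence constant.

The same holds for $\gamma(\omega',\omega,r)$. At $r=1$, the substitution $\tau_n\mapsto1-\tau_n$ is an isometric automorphism of $K_1$ that commutes with $\sigma$ and exchanges the two machines. So their values agree. ∎

### 4.4. Generic wirings are good

Call $h_j$ *generic* if its entries are distinct indeterminates reserved for $j$.

Suppose $\mathbf F=\mathbf F_1+\mathbf F_2$ with both lists balanced, and take $t^\pm=t_1^\pm+t_2^\pm$. Then all the objects in §4.2 split as direct sums. We identify $k^{2m_j}$ with the sum of the two corresponding spaces, matching first halves with first halves. Call $h_j$ *block-generic* if it is the direct sum of two generic matrices in disjoint sets of indeterminates.

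**Lemma 6.** *Let $j\in\mathcal J_+$, and suppose $h_j,h_j'$ are equal or have no indeterminate in common. Then $\gamma(\omega,\omega',r)$ is good at $j$, for every $r$, in each of these cases.*

*(a) Both $h_j$ and $h_j'$ are generic.*

*(b) $\mathbf F=\mathbf F_1+\mathbf F_2$; each of $h_j,h_j'$ is generic or block-generic; $g=g'$ is block diagonal; and $h_l=h_l'$ is block diagonal for every $l$ of higher level than $j$.*

*Proof.* Put $m=m_j$ and $h=(1-\tau)h_j+\tau h_j'$. We work only at the vertex $j$.

Since $N_j(j)=0$, the summand $(N_j^+)^{2m}$ of $W$ contributes $k^{2m}$ at $j$. The machine maps this directly to $\mathrm{Out}(j)=k^m\oplus k^m$ by $\operatorname{diag}(\varepsilon,\varepsilon^2)h$. It maps the rest of $(W\oplus\mathrm{In})(j)$ into $W(j)$. That map involves $h_l,h_l'$ only for $l$ of higher level than $j$, because $N_l^+(j)=0$ for all other $l\ne j$.

Replace $\operatorname{diag}(\varepsilon,\varepsilon^2)h$ by $\varepsilon\cdot\mathrm{id}$, and let $X_n',Y_n'$ be the resulting spaces. We form them over the subfield $K^\flat\subseteq K_r$ generated by the indeterminates not reserved for $j$. The indeterminates reserved for $j$ are algebraically independent over its residue field $\Omega^\flat$.

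By induction, $X_n(j)$ is obtained from $X_n'\otimes K_r$ by applying $\sigma^{i-1}(\operatorname{diag}(1,\varepsilon)h)$ in the $i$-th output slot, for each $i$. Let $\operatorname{pr}$ be the projection onto the first $m$ coordinates, and let $\bar h_i=(1-\bar\tau_{i-1})h_j+\bar\tau_{i-1}h_j'$ be the residue of $\sigma^{i-1}h$. Lifting an element of $Y_n'$ and then reducing its image shows that
$$\Theta_n:(y_i)_i\mapsto(\operatorname{pr}\bar h_iy_i)_i$$
maps $Y_n'\otimes\Omega$ into $Y_n\cap S_j^m(j)^n_\Omega$. It therefore suffices to prove that $\operatorname{rank}\Theta_n\ge mn-O(1)$.

We have $\dim Y_n'=mn+O(1)$. The proof of Lemma 3 gives $m$ elements of some $Y'_{n_0}$, supported in the first $i_0$ slots, whose $i_0$-th entries are independent. Choose a permutation matrix $\Pi$ such that these entries remain independent after applying $\operatorname{pr}\Pi$. In case (b), $Y_n'$ is the direct sum of the corresponding spaces for $\mathbf F_1$ and $\mathbf F_2$, so we can make these choices separately in the two blocks. Then $\Pi$ is block diagonal.

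The minors of $\Theta_n$ are polynomials over $\Omega^\flat$ in the indeterminate entries of $h_j,h_j'$. In both cases we may specialize $h_j$ and $h_j'$ to $\Pi$. Every $\bar h_i$ then becomes $\Pi$, and the shifts of the chosen elements have independent images. So the specialized map has rank at least $m(n-n_0)$, and hence so does $\Theta_n$. ∎

### 4.5. Definition of $\rho$

Define $\rho(\mathbf F)$ to be the value of $\gamma(\omega)$, where all the $h_j$ are generic. Renaming indeterminates does not affect it. By Lemmas 5 and 6(a), it does not depend on $g$. For the moment we regard $t^\pm$ as part of the data.

*Additivity.* Take such wirings for $\mathbf F_1$ and $\mathbf F_2$, in disjoint sets of indeterminates, and form their direct sum. The spaces $X_n$ are direct sums, so the rates add. Thus this machine is good and has value $\rho(\mathbf F_1)+\rho(\mathbf F_2)$.

Now replace the finitely many block-generic matrices $h_j$ by generic matrices in fresh indeterminates, one at a time, in order of increasing level. At each step, Lemma 6(a) gives goodness at the sinks already treated. Lemma 6(b) gives goodness at the current sink and at the remaining ones. By Lemma 5 the value never changes. The final value is $\rho(\mathbf F_1+\mathbf F_2)$.

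*Normalization.* If $m=0$, then (6) gives $\rho=\langle t\rangle$. In particular, the empty list with $t^+=t^-$ has value zero. By additivity, $\rho$ is therefore independent of the choice of $t^\pm$.

Finally, suppose the total class is $[Z_j]$. If $j\in\mathcal J_+$, then (6) gives $c(x)=0$. If $j\in\mathcal J_0$, it gives $c(x)=(x_j-1)(p_j-q_j)$. This vector is nonnegative by Lemma 4, while $p_j-q_j$ has entries of both signs. So again $c(x)=0$.

This proves Proposition 1 and completes the proof of Theorem A. ∎

## 5. Proof of Corollary B

Apply Theorem A to $M=\langle u\mid2u=3u\rangle$. In $V(R)$ we then have $2u=3u$ and $2u\not\le u$, where $u=[R]$.

The set $H=\{x\in V(R):u+x\le u\}$ is closed under sums and summands. Since $R$ is regular, $H=V(J)$ for an ideal $J$, and $V(R/J)=V(R)/H$ [AGOP, Proposition 1.4]. Two elements are identified in this quotient exactly when they become equal after adding elements of $H$.

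Put $S=R/J$. Then $S^2\cong S^3$, and $S\neq0$ because $u\notin H$. If $\bar u+\bar y=\bar u$ in $V(S)$, then $u+y\le u+x\le u$ for some $x\in H$, so $\bar y=0$. Thus $S$ is directly finite.

The isomorphism $S^2\cong S^2\oplus S$ shows that $M_2(S)$ is not directly finite. The distinct elements $\bar u$ and $2\bar u$ violate separativity. ∎

## 6. Simple examples

Let $k$ be countable. We use the row-and-column-finite approximation of Goodearl, Menal and Moncasi [GMM], followed by an inductive limit with point evaluations as in [G2].

Let $\Sigma$ be a finite monoid presentation with relations $p=q$, where $p,q\ne0$. Call $\Sigma$ *positive* if its generators admit positive integer weights $\mu_i$ satisfying the relations. The presented monoid $M(\Sigma)$ is conical, and the sum of the generators is an order-unit.

A *$\Sigma$-structure* on an algebra $A$ consists of:

- orthogonal idempotents $e_i$ with sum $1$, one for each generator;
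- for each relation, matrices giving mutually inverse isomorphisms between $\bigoplus_i(e_iA)^{p(i)}$ and $\bigoplus_i(e_iA)^{q(i)}$.

Algebras with a $\Sigma$-structure and a unary operation $x\mapsto x^\dagger$ satisfying $xx^\dagger x=x$ form a variety. Let $U(\Sigma)$ be its initial object. It is countable and regular, and it maps to every regular algebra with a $\Sigma$-structure. Mapping it to the algebra of Theorem A shows that
$$M(\Sigma)\to V(U(\Sigma))\ \text{ is an order-embedding.}\tag{7}$$

**Lemma 7.** *If $\Sigma$ is positive, then $U=U(\Sigma)$ embeds in a product of matrix algebras over $k$.*

*Proof.* Let $L=U^{(\mathbb N)}$ as a left module. Each $e_iL$ is infinite-dimensional, by (7). Choose a countable-dimensional right submodule $L'\subseteq L^*$ that separates points. The pairing between $e_iL$ and $L'e_i$ is nondegenerate, so back-and-forth elimination gives dual bases. In the resulting basis of $L$, the algebra $U$ acts faithfully by row-and-column-finite matrices.

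Let $L_n$ be spanned by the first $n\mu_i$ basis vectors of each $e_iL$, and let $\mathcal P=\prod_n\operatorname{End}L_n$. Let $\mathcal S\subseteq\mathcal P$ consist of the sequences $(x_n)$ for which there is $x\in U$ such that each row and each column of $x_n$ eventually equals that of $x$. Then $\mathcal S$ is a subalgebra, and $\lim:\mathcal S\to U$ is a homomorphism. It is surjective, by truncation.

Its kernel $J$ satisfies $J\mathcal PJ\subseteq J$. Every element of $J$ lies in a corner $f\mathcal Pf$ with $f\in J$ a sequence of diagonal idempotents. So $J$ is regular.

For $x\in\mathcal S$, choose a lift $y$ of $(\lim x)^\dagger$ and an inner inverse $z\in J$ of $x-xyx$. Then $x^\dagger=y+(1-yx)z(1-xy)$ is an inner inverse of $x$ that lifts $(\lim x)^\dagger$. In particular, $\mathcal S$ is regular.

Lift the $e_i$ by truncation. For a relation $p=q$, let $e_p,e_q$ be the corresponding diagonal idempotent matrices over $\mathcal S$. Lift the given isomorphism to $a=e_qae_p$, and choose $b=e_pbe_q$ with $aba=a$ and $bab=b$. Then $b$ lifts the inverse isomorphism.

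The idempotents $e_p-ba$ and $e_q-ab$ have entries in $J$. They have equal rank in every coordinate $n$, because the weights satisfy the relation. Choose mutually inverse isomorphisms $v,v'$ between them over $\mathcal P$. Their entries lie in $J\mathcal PJ\subseteq J$. So $a+v$ and $b+v'$ are mutually inverse lifts of the given isomorphisms.

Thus $\lim$ is a morphism in the variety. Since $U$ is initial, $\lim$ has a section, and $U$ embeds in $\mathcal P$. ∎

**Proof of Theorem C.** Let $\Sigma_0$ have generators $a,b,c,d,w$ and relations
$$2a=a+b=2b,\qquad2d=2c+w.$$
The weights $1,1,1,2,2$ show that it is positive. No relation applies to the word $b$, so $a\not\le b$. The Grothendieck group is free on $a,c,d$, with positive cone generated by $a,c,d,2d-2c$. So $d-c$ is not positive.

We construct positive presentations $\Sigma_n$ and finitely generated projective generators $T_n$ over $U_n=U(\Sigma_n)$, starting with $T_0=U_0$. Put $R_n=\operatorname{End}T_n$, and let $u_n$ be the sum of the generators of $\Sigma_n$.

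Given a nonzero $x\in R_n$, Lemma 7 provides a finite-dimensional left $U_n$-module $L$ such that $x$ acts nontrivially on $T_n\otimes_{U_n}L$. Choose $N>\dim(T_n\otimes_{U_n}L)$. Obtain $\Sigma_{n+1}$ by adding generators $e,f$ and the relation
$$Ne=u_n+f.$$
This presentation is positive. Write $e,f$ also for the new idempotents. The module $eU_{n+1}$ is a generator.

By initiality, $U_n$ maps to the corner of $U_{n+1}$ at $1-e-f$. So we have a $k$-linear functor on finitely generated projective modules,
$$\Phi_n(X)=\bigl(X\otimes_{U_n}(1-e-f)U_{n+1}\bigr)\oplus\bigl((X\otimes_{U_n}L)\otimes_keU_{n+1}\bigr).$$
Put $T_{n+1}=\Phi_n(T_n)$. The functor induces a unital homomorphism $R_n\to R_{n+1}$. On the second summand, the image of $x$ is a nonzero matrix over $k$. The ideal it generates contains a projection onto a copy of the generator $eU_{n+1}$, and so is all of $R_{n+1}$.

The $R_n$ are countable. We can therefore arrange that every element of every $R_n$ either maps to zero or has its image chosen as $x$ at some later stage. Then $R=\varinjlim R_n$ is countable, simple and regular. It is stably finite because each $R_n$ is, by Lemma 7. Also $V(R)=\varinjlim V(U_n)$, along the maps induced by the $\Phi_n$.

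Let $a_n,b_n,c_n,d_n,w_n\in M(\Sigma_n)$ be the successive images of $a,b,c,d,w$. Each is the class of a summand of $T_n$, so each step adds fewer than $N$ copies of $e$ to it.

The new relation cannot be applied to a word containing no $f$ and fewer than $N$ copies of $e$. Hence $a_{n+1}\le b_{n+1}$ implies $a_n\le b_n$. By induction and (7), $a\not\le b$ in $V(R)$, although $2a=a+b=2b$. This proves (1).

The Grothendieck groups of the $M(\Sigma_n)$ satisfy $G_{n+1}=G_n\oplus\mathbb Ze$, with positive cone generated by $G_n^+$, $e$ and $Ne-u_n$. If a positive element has $e$-coefficient less than $N$, its $G_n$-component is positive. So $d_n-c_n\notin G_n^+$ for all $n$.

If $d-c$ were positive in $K_0(R)$, then $c_n+lu_n\le d_n+lu_n$ would hold in $V(U_n)$ for some $n,l$. By (7) it would hold in $M(\Sigma_n)$, a contradiction. On the other hand, $2(d-c)=w$ is the class of a nonzero projective module, and it is nonzero in $K_0(R)$ by stable finiteness. This proves (2). ∎

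The countability of $k$ cannot be dropped in Theorem C. A simple stably finite regular ring has a rank function, so it has no uncountable direct sum of nonzero one-sided ideals. Over an uncountable field, such a regular algebra is unit-regular [GM].
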